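\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\Aa{\mathcal{A}}
\def\Dd{\mathcal{D}}
\def\Ee{\mathcal{E}}
\def\Gg{\mathcal{G}}
\def\B{\mathfrak{B}}
\def\he{\mathsf{e}}
\def\eps{\varepsilon}
\def\d{\,\mathrm{d}}
\def\one{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Relaxation of a Fermi gas]{Exponential relaxation at every temperature and Landau's $T^2$ law for the Boltzmann--Fermi--Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spatially homogeneous Boltzmann--Fermi--Dirac equation in dimension three, with cutoff hard potentials. We show that every conservative solution converges exponentially fast to equilibrium, however cold the gas is. The relative entropy decays at a rate $cT^2$, with constants that depend neither on the initial datum nor on the temperature $T\le T_0$. For hard spheres, we determine the optimal value of $c$ in the limit $T\to0$. This establishes the relaxation law of Fermi liquid theory for the nonlinear equation with arbitrary data. We also obtain Cercignani's inequality for super-quadratic kernels without any lower bound on the density of vacant states. The starting point is a square-root estimate for two-point fluxes with exclusion, borrowed from the analysis of a finite volume scheme by Canc\`es, Herda and Massimini.
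\end{abstract}

\keywords{Quantum Boltzmann equation, Pauli exclusion, entropy dissipation, Fermi liquid.}
\subjclass[2020]{82C40, 35Q20, 35B40.}
\maketitle

\section{Presentation of the problem}

\subsection{The Boltzmann--Fermi--Dirac model}
In a homogeneous gas of fermions, the occupation number $f(t,v)\in[0,1]$ of the velocity $v\in\R^3$ evolves by binary collisions. A pair $(v_1,v_2)$ with relative velocity $z=v_1-v_2$ is turned into
\[
v_3=\tfrac12(v_1+v_2+|z|\sigma),\qquad v_4=\tfrac12(v_1+v_2-|z|\sigma),\qquad\sigma\in\Sp,
\]
provided the two target states are vacant. We write $\bar f=1-f$, $f_i=f(v_i)$, $\Delta f=f_1+f_2-f_3-f_4$ and $\jb v=(1+|v|^2)^{1/2}$. The equation reads
\begin{equation}\label{eq:BFD}
\partial_tf_1=\int_{\R^3\times\Sp}B\,(\Pi^+-\Pi^-)\d\sigma\d v_2,\qquad
\Pi^-=f_1f_2\bar f_3\bar f_4,\quad\Pi^+=\bar f_1\bar f_2f_3f_4 .
\end{equation}
For the evolution problem we consider the hard potentials
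\begin{equation}\label{eq:hard}
B=|z|^\gamma\,b(\sigma\cdot z/|z|),\qquad0<\gamma\le1,\qquad b\text{ even},\quad0<b_0\le b\le b_1 ,
\end{equation}
among which are the hard spheres $B=|z|$. For the functional inequalities we only need
\begin{equation}\label{eq:lower}
B\ge b_0|z|\jb z^{\gamma-1},\qquad0<\gamma\le2 .
\end{equation}
This covers \eqref{eq:hard} and, with $\gamma=2$, the super-quadratic kernels $B\ge1+|z|^2$.

\subsection{Equilibria}\label{ssec:eq}
After a translation and a dilation, we may assume that $f$ has the mass and the momentum of the Fermi ball $\mathbb B=\{|v|<1\}$. For a temperature $T>0$, set
\[
\eps=|v|^2-1,\qquad x=\frac\eps T,\qquad M=M_T=\frac1{1+e^{x-\alpha_T}},
\]
where $\alpha_T$ is fixed by $\int M=|\mathbb B|$. The function $T\mapsto\alpha_T$ is continuous. It tends to $0$ with $T$, because $T^{-1}\int((1+e^{x-\alpha})^{-1}-\one_{\mathbb B})\d v\to2\pi\alpha$ for each $\alpha$. We introduce
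\[
\Aa_T=\Big\{f:\R^3\to[0,1]\ \Big|\ \int(f-M_T)\,(1,v,|v|^2)\d v=0\Big\}.
\]
We use two results of Lu \cite{Lu}. First, a normalized $f$ of finite energy is either the stationary state $\one_{\mathbb B}$ or an element of $\Aa_T$ for some $T>0$. Second, $M_T$ is the only element of $\Aa_T$ for which $\Pi^+=\Pi^-$ a.e. We denote by $\Pi_M=\prod_i(M_i\bar M_i)^{1/2}$ the common value of $\Pi^\pm$ at equilibrium.

\subsection{Entropy structure of the model}
For $p,q\in[0,1]$, let
\[
h(p|q)=p\log\frac pq+\bar p\log\frac{\bar p}{\bar q},\qquad
\he(p,q)=(\sqrt p-\sqrt q)^2+(\sqrt{\bar p}-\sqrt{\bar q})^2 .
\]
Given $f\in\Aa_T$, we abbreviate $h=h(f|M)$ and $\he=\he(f,M)$. The relative entropy is $H(f)=\int h\d v$, and its dissipation is
\[
D(f)=\frac14\int B\,(\Pi^--\Pi^+)\log\frac{\Pi^-}{\Pi^+}\d\sigma\d v_1\d v_2\ \ge\ \Dd(f):=\int B\big(\sqrt{\Pi^-}-\sqrt{\Pi^+}\big)^2\d\sigma\d v_1\d v_2 .
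\]
We also set $N_k(F)=\int\jb v^kF\d v$.

The following facts are proved in \cite{Lu,LW}, see also \cite{AP}. Under \eqref{eq:hard}, each $f^{\rm in}\in\Aa_T$ gives rise to a unique mild solution of \eqref{eq:BFD} with $f(t)\in\Aa_T$ for all $t\ge0$. It is continuous in $L^1$, all its moments $N_k(f(t))$ are locally bounded on $(0,\infty)$, and
\begin{equation}\label{eq:EDE}
H(f(t))+\int_0^tD(f(s))\d s=H(f^{\rm in}).
\end{equation}

\subsection{Goal and positioning of the paper}
At low temperature, almost all collisions are forbidden by the exclusion principle. Fermi liquid theory predicts, from a linearization near the Fermi surface, a relaxation rate of order $T^2$ \cite{AK,BS,JSW}. Our goal is to prove this law for \eqref{eq:BFD} with arbitrary data.

Strong convergence to $M$ was obtained by Lu and Wennberg \cite{LW} at high temperature, and by Liu and Lu \cite{LiuLu} at every temperature. Neither work gives a rate, and this question is raised in \cite{LiuLu}. For classical particles, Cercignani's inequality $D\ge cH$ fails for hard spheres \cite{BC} and holds for super-quadratic kernels \cite{Vi}. The convergence is nevertheless exponential for hard potentials \cite{Mo}. Borsoni \cite{Bo} transferred the classical entropy inequalities to fermions under the non-saturation condition $\inf\bar f>0$. Borsoni and Lods \cite{BL} verified this condition along solutions when the quantum parameter is small, which in our units means that $T$ is large, and deduced an algebraic rate. The lower bounds on $\bar f$ of An and Park \cite{AP} hold at every temperature, but they are not uniform in time. For the simpler Fokker--Planck model, Alonso and Lods \cite{AL} recently obtained quantitative convergence for arbitrarily cold data. To our knowledge, no rate was available for \eqref{eq:BFD}--\eqref{eq:hard} with general cold data.

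The same lack of a lower bound on the vacancies occurs in ion transport with size exclusion. Canc\`es, Herda and Massimini \cite{CHM} discretize that model with a flux between cells $K$ and $L$ which, for one species, is
\begin{equation}\label{eq:CHM}
u_K\bar u_L\,\B(y)-u_L\bar u_K\,\B(-y),\qquad\B(y)=\frac y{e^y-1}.
\end{equation}
Their key estimate \cite[Section 3.3]{CHM}, a discrete version of one in \cite{GJ}, never divides by $\bar u$. The dissipation is bounded below by the square of the cross difference $\sqrt{u_K\bar u_L}-\sqrt{u_L\bar u_K}$, up to an error due to the self-consistent field. This cross difference then controls the unknowns with no degenerate weight.

A collision is a flux of this type between $v_1$ and $v_3$, with rates supplied by $v_2$ and $v_4$. The correspondence is exact near the Fermi surface. Indeed $\int_\R F(x)\bar F(x-y)\d x=\B(y)$ for $F(x)=(1+e^x)^{-1}$, so partners at equilibrium produce precisely \eqref{eq:CHM}. We apply the cross-difference estimate to the collisions in which one excitation of the Fermi ball decays into three. The self-consistency error turns out to be proportional to the excitation energy, which is conserved and of order $T^2$. This confines the problem to a shell of width $T$, where we conclude by compactness, uniformly as $T\to0$.

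Several other ideas are borrowed. The compactness step adapts the smoothing of the gain term due to Lions \cite{Li}, and it uses the positivity of the quartic collision integral exploited in \cite{LiuLu}. Square-root fluctuations are a familiar tool in hydrodynamic limits \cite{GSR}. The diagonalization of the limiting linear operator in Section~\ref{ssec:gap} follows the physics literature \cite{BS,JSW}.

\section{The collision measure and main results}

\subsection{The collision measure}
Let $r_i=|v_i|$ and
\[
\mathrm d\Gamma=|z|\d\sigma\d v_1\d v_2=8\,\delta(v_1+v_2-v_3-v_4)\,\delta(\Delta\eps)\d v_1\d v_2\d v_3\d v_4 .
\]
This measure is invariant under the permutations $(12)$, $(34)$ and $(13)(24)$. On its support we define the symmetric quantities
\[
d_{12}=d_{34}=|v_1+v_2|,\qquad d_{13}=d_{24}=|v_1-v_3|,\qquad d_{14}=d_{23}=|v_1-v_4| .
\]
Each $d_{ij}$ equals $|v_i\pm v_j|$, hence is a function of $(v_i,v_j)$. For $|r-r'|<|P|<r+r'$, let $\mu_{P,r,r'}$ be the uniform probability on the circle of pairs $(v,P-v)$ with $|v|=r$ and $|P-v|=r'$. We set $\mu_{P,r,r'}=0$ otherwise. The next lemma gathers classical computations.

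\begin{lem}[Marginals of $\Gamma$]\label{lem:Gamma}
There holds
\begin{equation}\label{eq:rep}
\mathrm d\Gamma=\frac{2\pi^2}{|P|^2}\d\mu_{P,r_1,r_2}(v_1,v_2)\d\mu_{P,r_3,r_4}(v_3,v_4)\d P\d\eps_1\d\eps_3\d\eps_4,\qquad\eps_2=\eps_3+\eps_4-\eps_1 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] Given $v_1$, the pair $(\eps_3,\eps_4)$ has density $8\pi^2\min_ir_i/r_1$ on the set where all $\eps_i>-1$. Given $v_1$ and the energies, each $d_{1j}$ is uniformly distributed on an interval of length $2\min_ir_i$.
\item[(ii)] If $i,j,k$ are distinct and $F,E\ge0$ are functions of $(v_i,v_j)$, then
\[
\int F\,\one_{|\eps_k|\le E}\d\Gamma\le8\pi\iint\frac{FE}{d_{ij}}\d v_i\d v_j .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Cylindrical coordinates around $P=v_1+v_2$ give $\mathrm dv_1\d v_2=\frac\pi{2|P|}\d\mu_{P,r_1,r_2}\d\eps_1\d\eps_2\d P$. Applying this to both pairs yields \eqref{eq:rep}. Applying it only to $(v_3,v_4)$ yields (ii) for $(i,j)=(1,2)$.

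By \eqref{eq:rep}, given the energies, $|P|$ is uniform on the intersection of $(|r_1-r_2|,r_1+r_2)$ and $(|r_3-r_4|,r_3+r_4)$. These intervals are nested since $r_1^2+r_2^2=r_3^2+r_4^2$, and the smaller one has length $2\min r_i$. Thus $(\eps_1,\eps_3,\eps_4)$ has density $16\pi^3\min r_i$. Rotation invariance and division by $2\pi r_1$ give the density in (i). The remaining assertions follow from the same computation with $P=v_1-v_3=v_4-v_2$, and from the symmetries of $\Gamma$.
\end{proof}

\subsection{Main results and organization of the paper}
Fix an arbitrary $T_0>0$. Throughout the paper $0<T\le T_0$. Unless otherwise stated, the positive constants $c,C$ may depend on $T_0,\gamma,b_0,b_1$, but not on $T$ or $f$. Our first result is a functional inequality with the weight
\[
W=1+x^2\jb v^{\gamma-4}.
\]

\begin{theo}\label{theo:1}
Assume \eqref{eq:lower} and let $f\in\Aa_T$. If $\gamma<2$, assume also that $N_6(f)\le\Lambda$, and let $c$ depend on $\Lambda$. Then
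\begin{equation}\label{eq:coer}
\Dd(f)\ge c\,T^2\int W\he\d v .
\end{equation}
If $\gamma=2$, Cercignani's inequality $D(f)\ge c\,T^2H(f)$ holds for all $f\in\Aa_T$. When $B\le C\jb z^2$, the factor $T^2$ in this inequality is optimal as $T\to0$.
\end{theo}

The function $f$ may take the values $0$ and $1$ on arbitrary sets. For hard potentials, \eqref{eq:coer} does not control the entropy carried by very fast particles. The dynamics makes up for this, which leads to our main result.

\begin{theo}\label{theo:2}
Assume \eqref{eq:hard}. For every $T\le T_0$ and every $f^{\rm in}\in\Aa_T$, the solution of \eqref{eq:BFD} satisfies
\[
H(f(t))\le C\,e^{-cT^2t}\,H(f^{\rm in}),\qquad\|f(t)-M\|_{L^1}\le C\,T\,e^{-cT^2t/2},\qquad t\ge0 .
\]
\end{theo}

Since $T_0$ is arbitrary, this covers every datum of finite mass and energy other than the stationary Fermi balls. For hard spheres, we identify the constant in the $T^2$ law.

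\begin{theo}\label{theo:3}
Let $B=|z|$ and
\[
\lambda_\star=\frac{2\pi^4}7\big(\sqrt{217}-5\big).
\]
For every $\lambda\in(0,\lambda_\star)$, there exist $T_\lambda,C_\lambda>0$ such that, for $T\le T_\lambda$,
\begin{equation}\label{eq:sharp}
H(f(t))\le C_\lambda\,e^{-2\lambda T^2t}\,H(f^{\rm in})\qquad\text{for all }f^{\rm in}\in\Aa_T\text{ and }t\ge0 .
\end{equation}
If $\lambda>\lambda_\star$, then \eqref{eq:sharp} fails for every small enough $T$, even if $C_\lambda$ is allowed to depend on $T$.
\end{theo}

Apart from $\lambda_\star$, our constants come from compactness arguments and are not explicit. We make no claim of uniformity in the classical limit $T_0\to\infty$.

Section~\ref{sec:apriori} contains the a priori bounds, and in particular the cross-difference estimate. Theorem~\ref{theo:1} is proved in Section~\ref{sec:coer}, Theorem~\ref{theo:2} in Section~\ref{sec:time}, and Theorem~\ref{theo:3} in Section~\ref{sec:exact}.

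\section{Uniform a priori bounds}\label{sec:apriori}

In this section and the next one, we assume \eqref{eq:lower}.

\subsection{Bounds on the excitations}
For $f\in\Aa_T$, the function $a=|f-\one_{\mathbb B}|$ counts particles outside $\mathbb B$ and holes inside. Its equilibrium value $m=|M-\one_{\mathbb B}|$ satisfies $m\le Ce^{-|x|}$ and $\bar m\ge c$, and we have $\he=\he(a,m)$. With $\theta=v/|v|$, there holds $\mathrm dv=\frac T2\sqrt{1+Tx}\d x\d\theta$. The constraints on mass and energy therefore give
\begin{equation}\label{eq:energy}
\int|\eps|\,a\d v=\int\eps\,(f-\one_{\mathbb B})\d v=\int|\eps|\,m\d v\le CT^2 .
\end{equation}
We shall use the pointwise bounds
\begin{equation}\label{eq:point}
(f-M)^2\le\he\le h\le\frac{(f-M)^2}{M\bar M},\qquad h\le C\jb x\,\he,\qquad\frac\he2\le|f-M|\le\he+2\sqrt{m\he}.
\end{equation}
The first chain is the usual comparison of divergences between Bernoulli laws. The second bound follows from $s\log s-s+1\le C(1+\log^+s)(\sqrt s-1)^2$, since $f/M$ and $\bar f/\bar M$ are at most $Ce^{|x|}$. The last one follows by factoring $a-m$ and $\bar a-\bar m$ as differences of squares. Since $|\{|x|\le1\}|\le CT$, we deduce from \eqref{eq:energy} and \eqref{eq:point} that
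\begin{equation}\label{eq:HT}
\int\he\d v\le H(f)\le CT,\qquad\|f-M\|_{L^1}\le C\sqrt{T H(f)}.
\end{equation}
Finally, $\jb v^2=2+Tx\le C\jb x$, so that
\begin{equation}\label{eq:W}
W\ge c\jb x^{\gamma/2}\quad\text{on }\R^3,\qquad T^2W\ge c|v|^\gamma\quad\text{for }|v|\ge2 .
\end{equation}

\subsection{The cross-difference estimate}
For a single species, the algebraic step of \cite{CHM} takes the form
\begin{equation}\label{eq:cross}
\he(p,q)\le2\big(\sqrt{p\bar q}-\sqrt{q\bar p}\big)^2,\qquad p,q\in[0,1].
\end{equation}
Indeed, if $\vartheta\in[0,\pi/2]$ is the angle between the unit vectors $(\sqrt p,\sqrt{\bar p})$ and $(\sqrt q,\sqrt{\bar q})$, the two sides are $2(1-\cos\vartheta)$ and $2\sin^2\vartheta$.

\begin{prop}[Control away from the Fermi surface]\label{prop:Garding}
For all $f\in\Aa_T$,
\[
\int W\he\d v\le C\,T^{-2}\Dd(f)+C\int\he\d v .
\]
\end{prop}
\begin{proof}
Let $E=|\eps_1|$, $E'=\min(E,1)$ and $\varsigma=\operatorname{sign}\eps_1$. Denote by $\Gg$ the set of collisions such that
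\[
-\varsigma\eps_2\in[E'/4,E'/3],\qquad\varsigma\eps_3\in[E/4,E/3],\qquad d_{12},d_{13},d_{14}\ge\jb{v_1}/60 .
\]
The first two conditions imply $\varsigma\eps_4\in[E/3,3E/4]$ and $\min r_i/r_1\ge c/\jb{v_1}$.

Let us first bound the measure of $\Gg$ from below. If $E\ge1/2$, then $E\ge\jb{v_1}^2/5$, and the third condition follows from the first two:
\[
d_{1j}\ge|r_1-r_j|=\frac{|\eps_1-\eps_j|}{r_1+r_j}\ge\frac{E}{12\jb{v_1}}\ge\frac{\jb{v_1}}{60}.
\]
If $E<1/2$, all $r_i^2$ lie in $[1/2,3/2]$. By Lemma~\ref{lem:Gamma}(i), the third condition then removes less than half of the collisions with given $v_1$ and given energies. In both cases the measure of $\Gg$ given $v_1$ is at least $cEE'/\jb{v_1}$. Since $E'\ge E/\jb{v_1}^2$, we get
\begin{equation}\label{eq:G1}
\int_\Gg\jb{v_1}^{\gamma-1}\he_1\d\Gamma\ge c\int\eps^2\jb v^{\gamma-4}\he\d v .
\end{equation}

Next, set $U=\sqrt{\bar a_2\bar a_3\bar a_4}$ and $V=\sqrt{a_2a_3a_4}$, and define $U_M,V_M$ in the same way from $m$. Because of the signs of the energies on $\Gg$,
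\[
\big|\sqrt{\Pi^-}-\sqrt{\Pi^+}\big|=\big|\sqrt{a_1}\,U-\sqrt{\bar a_1}\,V\big|,\qquad\sqrt{m_1}\,U_M=\sqrt{\bar m_1}\,V_M .
\]
The second identity implies
\[
\sqrt{a_1}\,U_M-\sqrt{\bar a_1}\,V_M=(U_M^2+V_M^2)^{1/2}\big(\sqrt{a_1\bar m_1}-\sqrt{m_1\bar a_1}\big).
\]
As $U_M\ge c$, inequality \eqref{eq:cross} gives
\[
c\,\he_1\le\big(\sqrt{\Pi^-}-\sqrt{\Pi^+}\big)^2+a_1(U-U_M)^2+(V-V_M)^2 .
\]
Telescoping the two products, we obtain on $\Gg$
\begin{equation}\label{eq:G2}
c\,\he_1\le\big(\sqrt{\Pi^-}-\sqrt{\Pi^+}\big)^2+a_1(\he_2+\he_3+\he_4)+a_3\he_2+a_4\he_3+m_3\he_4 .
\end{equation}

We integrate \eqref{eq:G2} against $\jb{v_1}^{\gamma-1}\one_\Gg\d\Gamma$. Since $|v_2|\le2$ on $\Gg$, the first term contributes at most $C\Dd(f)$. Each of the other terms is bounded by some $\he_i(a_j+m_j)$ with $i\ne j$ and $j\in\{1,3,4\}$. For such $j$, we have on $\Gg$ both $\max_k|\eps_k|\le4|\eps_j|$ and $\jb{v_1}^{\gamma-1}\le60\,d_{ij}$. By Lemma~\ref{lem:Gamma}(ii) and \eqref{eq:energy}, the contribution of each term is at most
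\[
C\int\he\d v\int|\eps|(a+m)\d v\le CT^2\int\he\d v .
\]
Together with \eqref{eq:G1}, this proves the proposition.
\end{proof}

\subsection{Bounds at large velocities}

\begin{lem}[Fast particles are not blocked]\label{lem:fast}
There exists $L_1\ge2$, depending only on $T_0$, such that every $f\in\Aa_T$ satisfies
\begin{equation}\label{eq:loss}
\nu^-(v_1):=\int Bf_2\bar f_3\bar f_4\d\sigma\d v_2\ge c\jb{v_1}^\gamma\qquad\text{for a.e. }|v_1|\ge L_1 .
\end{equation}
If $\gamma=2$, then moreover $\int_{|v|>L}|v|^2f\d v\le C(\Dd(f)+L^{-2})$ for all $L\ge L_1$.
\end{lem}
\begin{proof}
The energy being bounded, there is $L_0\ge1$ such that $\{|v|\le L_0\}$ carries half of the mass of $f$. Let $\Gg'=\{|v_2|\le L_0,\ \min(|v_3|,|v_4|)\ge|v_1|/2\}$. As $|v_1|\to\infty$, the proportion of admissible $\sigma$ tends to $1/2$, uniformly for $|v_2|\le L_0$. Hence $\int\one_{\Gg'}|z|f_2\d\sigma\d v_2\ge c|v_1|$ for large $|v_1|$.

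For large $|v_1|$ we also have $d_{13}=|v_4-v_2|\ge|v_1|/4$ on $\Gg'$, and likewise for $d_{14}$. Lemma~\ref{lem:Gamma}(ii) with $k=2$ gives $\int\one_{\Gg'}|z|(f_3+f_4)\d\sigma\d v_2\le C/|v_1|$. Since $f_2\bar f_3\bar f_4\ge f_2-f_3-f_4$, we find
\[
\int\one_{\Gg'}|z|f_2\bar f_3\bar f_4\d\sigma\d v_2\ge c|v_1|,
\]
which implies \eqref{eq:loss}. For $\gamma=2$, use this bound and $\Pi^-\le2(\sqrt{\Pi^-}-\sqrt{\Pi^+})^2+2f_3f_4$ to get
\[
\int_{|v|>L}|v|^2f\le C\Dd(f)+C\iint_{|v_3|,|v_4|\ge L/2}\jb{v_3-v_4}^2f_3f_4\d v_3\d v_4\le C\Dd(f)+CL^{-2}.\qedhere
\]
\end{proof}

\section{Coercivity of the dissipation}\label{sec:coer}

Consider temperatures $T_n\to T_\infty\in[0,T_0]$, and set $M^n=M_{T_n}$, $\mathrm d\ell_n=T_n^{-1}\d v$ and $\Gamma_n=T_n^{-3}\Gamma$. We work on a space $X$, with generic point $\xi$, chosen as follows.

If $T_\infty>0$, then $X=\R^3$, and $M^\infty,\ell_\infty,\Gamma_\infty$ are defined as above with $T=T_\infty$.

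If $T_\infty=0$, then $X=\R\times\Sp$. We transport functions and measures through $v=\sqrt{1+T_nx}\,\theta$, which makes sense on any compact subset of $X$ for large $n$. The limit objects are $v=\theta$, $M^\infty=(1+e^x)^{-1}$, $\mathrm d\ell_\infty=\frac12\d x\d\theta$, and
\begin{equation}\label{eq:Ginf}
\mathrm d\Gamma_\infty=\frac{2\pi^2}{|P|^2}\d\mu_{P,1,1}(\theta_1,\theta_2)\d\mu_{P,1,1}(\theta_3,\theta_4)\d P\d x_1\d x_3\d x_4,\qquad x_2=x_3+x_4-x_1 .
\end{equation}

In both cases $M^n\to M^\infty$ and $\mathrm d\ell_n/\mathrm d\ell_\infty\to1$ locally uniformly. Moreover $\Gamma_n\to\Gamma_\infty$ against $C_c(X^4)$, by \eqref{eq:rep} and dominated convergence.

\subsection{Compactness of the collision integrals}
Let $K\subset X$ be compact and $n\le\infty$ be large. By Lemma~\ref{lem:Gamma}(i), the one-point marginals of $\Gamma_n|_{K^4}$ are at most $C_K\ell_n$. Conversely, there is a compact set $K'$ such that
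\begin{equation}\label{eq:marg}
\text{the first marginal of }\Gamma_n|_{K'^4}\text{ is at least }8\pi^2\ell_n\text{ on }K .
\end{equation}
Indeed, if $K\subset\{|x|\le R\}$, it suffices to keep $x_3,x_4\in[R,R+1]$, in which case $r_1=\min r_i$.

By Lemma~\ref{lem:Gamma}(ii), the two-point marginals of $\Gamma_n|_{K^4}$ are at most $C_Kd_{ij}^{-1}\ell_n\otimes\ell_n$. The kernel $d_{ij}^{-1}$ is bounded in $L^{3/2}(K)$ in each variable, uniformly in the other variable and in $n$. When $T_\infty=0$, this follows from $|v_i\pm v_j|\ge c|\theta_i\pm\theta_j|$. H\"older's inequality and interpolation then give, for $i\ne j$,
\begin{equation}\label{eq:bil}
\int_{K^4}|p_iq_j|\d\Gamma_n\le C_K\min\big(\|p\|_{L^1(K)}\|q\|_{L^3(K)},\ \|p\|_{L^{3/2}(K)}\|q\|_{L^{3/2}(K)}\big).
\end{equation}
Now expand $\Pi^--\Pi^+$ around $M=M^n$. It is affine in each $f_i$, so the remainder is at most $C\sum_{i\ne j}|f-M|_i|f-M|_j$. The first bound in \eqref{eq:bil} and $|f-M|\le1$ yield
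\begin{equation}\label{eq:lin}
\int_{K^4}\Big|\Pi^--\Pi^+-\Pi_M\,\Delta\Big(\frac{f-M}{M\bar M}\Big)\Big|^2\d\Gamma_n\le C_K\|f-M\|_{L^2(K)}^{8/3}.
\end{equation}

\begin{lem}[Weak continuity]\label{lem:weak}
Let $\varphi\in C_c(X^4)$ and let $i,j,k$ be distinct. If $p^n,q^n,y^n$ converge weakly-$\star$ in $L^\infty(X)$ to $p,q,y$, then
\[
\int\varphi\,p^n_iq^n_jy^n_k\d\Gamma_n\longrightarrow\int\varphi\,p_iq_jy_k\d\Gamma_\infty .
\]
The same holds when $y^n=1$ and $p^n,q^n$ converge weakly in $L^2_{\rm loc}(X)$.
\end{lem}
\begin{proof}
For constant sequences, the first claim follows from $\Gamma_n\to\Gamma_\infty$ and the bound on the one-point marginals, by approximation with continuous functions. It therefore suffices to prove that the limit exists and depends only on $(p,q,y)$.

By symmetry, we take $(i,j,k)=(1,3,4)$. On the support of $\Gamma_n$, the point $\xi_2$ is a fixed continuous function of the three others, up to a locally uniform error $o(1)$. When $T_\infty=0$, this reads $x_2=x_3+x_4-x_1$ and $\theta_2=\theta_3+\theta_4-\theta_1+O(T_n)$. By the Stone--Weierstrass theorem, we may replace $\varphi$ by a product of compactly supported functions of $\xi_1,\xi_3,\xi_4$. We absorb these into $p^n,q^n,y^n$, which are then supported in some $\{|x|\le R\}$.

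Write $v_3=v_1+s\omega$ and $v_4=v_1+s'\omega'$ in polar coordinates. Then $\Delta\eps=2ss'\,\omega\cdot\omega'$, and
\begin{equation}\label{eq:Funk}
\int p^n_1q^n_3y^n_4\d\Gamma_n=4\int p^n\,\big(J_nq^n,\mathcal FJ_ny^n\big)_{L^2(\Sp)}\d\ell_n,\qquad J_nq(v,\omega)=\frac1{T_n}\int_0^\infty q(v+s\omega)\,s\d s .
\end{equation}
Here $\mathcal F$ is the Funk transform, with kernel $\delta(\omega\cdot\omega')$. It is compact on $L^2(\Sp)$, since its eigenvalues $2\pi P_l(0)$ tend to $0$, where $P_l$ is the Legendre polynomial.

The functions $J_nq^n$ are uniformly bounded on $\{|x|\le R\}$. Indeed, the integrand vanishes unless $|s(s+2v\cdot\omega)|\le\rho:=2RT_n$. The range $s\le2\sqrt\rho$ contributes at most $2\rho$ to $\int s\d s$. In the remaining range $|s+2v\cdot\omega|\le s/4$, so the derivative of $s(s+2v\cdot\omega)$ is at least $3s/4$, and the contribution is at most $3\rho$.

For fixed $\xi\in X$, with velocity $v$, and for $\psi\in C(\Sp)$, we have
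\[
\int_{\Sp}J_nq^n\,\psi\d\omega=\int q^n(v')\,\psi\Big(\frac{v'-v}{|v'-v|}\Big)\frac{\mathrm d\ell_n(v')}{|v'-v|}.
\]
Viewed on $X$, the kernel converges a.e. and is bounded in $L^{3/2}_{\rm loc}$, so it converges in $L^1_{\rm loc}$. Hence $J_nq^n(\xi,\cdot)$ converges weakly in $L^2(\Sp)$ to a limit determined by $q$, and similarly for $y^n$. The scalar product in \eqref{eq:Funk} thus converges pointwise and boundedly, which proves the first claim.

For the second claim, truncate $p^n$ and $q^n$ at height $L$. The errors are $O(L^{-1/3})$ in $L^{3/2}(K)$, uniformly in $n$. We conclude from the first claim along subsequences and from the second bound in \eqref{eq:bil}.
\end{proof}

\subsection{Identification of the limit}
Consider now $f^n\in\Aa_{T_n}\setminus\{M^n\}$, with $N_6(f^n)\le\Lambda$ if $\gamma<2$. Set
\[
\delta_n^2=\int\he^n\d\ell_n,\qquad u^n=\frac{f^n-M^n}{\delta_n},
\]
and assume that
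\begin{equation}\label{eq:seq}
\Dd(f^n)\le CT_n^3\delta_n^2,\qquad\Dd(f^n)\to0 .
\end{equation}
By \eqref{eq:point} and \eqref{eq:HT}, along a subsequence $\delta_n\to\delta_\infty<\infty$ and $u^n\rightharpoonup u$ in $L^2_{\rm loc}(X)$. Proposition~\ref{prop:Garding} gives
\begin{equation}\label{eq:tight}
\int W\he^n\d\ell_n\le C\delta_n^2 .
\end{equation}

\begin{lem}[Conservation laws in the limit]\label{lem:cons}
The function $\jb xu$ is $\ell_\infty$-integrable, and $\int u\,(1,v,x)\d\ell_\infty=0$.
\end{lem}
\begin{proof}
The identities hold for $u^n$, and $|v|\le C\jb x$. It is thus enough to show that
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\int_{|x|>R}|xu^n|\d\ell_n=0 .
\]
We use the last bound in \eqref{eq:point}. The term $\sqrt{m\he}$ is handled by the Cauchy--Schwarz inequality and $m\le Ce^{-|x|}$. For the term $\he$, fix $L\ge L_1$. By \eqref{eq:tight}, the integral of $|x|\he^n$ over $\{|x|>R,\ |v|\le L\}$ is at most $C_L\delta_n^2/R$. By H\"older's inequality, \eqref{eq:W} and \eqref{eq:tight},
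\[
\int_{|v|>L}|x|\he^n\d\ell_n\le T_n^{-2}\Big(\int_{|v|>L}|v|^\gamma\he^n\d v\Big)^{2/3}\rho_{n,L}^{1/3}\le C\delta_n^{4/3}\rho_{n,L}^{1/3},\qquad\rho_{n,L}=\int_{|v|>L}|v|^{6-2\gamma}\he^n\d v .
\]
Since $\he^n\le2(f^n+M^n)$, we have $\limsup_n\rho_{n,L}\to0$ as $L\to\infty$. This follows from the moment bound if $\gamma<2$, and from Lemma~\ref{lem:fast} and \eqref{eq:seq} if $\gamma=2$. It remains to divide by $\delta_n$ and to let $n$, $R$ and $L$ tend to infinity in this order.
\end{proof}

\begin{lem}[Rigidity]\label{lem:rigid}
\begin{enumerate}
\item[(a)] If $g\in L^2_{\rm loc}(X)$ and $\Delta g=0$ $\Gamma_\infty$-a.e., then $g$ is a linear combination of $1$, $x$ and the components of $v$.
\item[(b)] Let $f:X\to[0,1]$ satisfy $\Pi^+=\Pi^-$ $\Gamma_\infty$-a.e. If $\jb x(f-M^\infty)$ is integrable and $\int(f-M^\infty)(1,v,x)\d\ell_\infty=0$, then $f=M^\infty$.
\end{enumerate}
\end{lem}
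\begin{proof}
If $T_\infty>0$, then (a) is the classical description of collision invariants \cite[Chapter 3]{CIP}, and (b) is the result of Lu recalled in Section~\ref{ssec:eq}. Let $T_\infty=0$. Note that the law of $(\theta_1,\theta_2)$ in \eqref{eq:Ginf} is equivalent to the surface measure, since $\mathrm d\theta_1\d\theta_2=2\pi|P|^{-1}\d\mu_{P,1,1}\d P$.

We first check that any $\zeta\in L^1(\Sp)$ with $\Delta\zeta=0$ a.e. is affine; such invariants are studied in \cite{AA}. The solutions form a closed rotation-invariant space. If $\zeta$ has a nonzero component of degree $l$, then all spherical harmonics of degree $l$ are solutions, and in particular so is $(\theta^1+\mathrm i\theta^2)^l$, where superscripts denote coordinates. Evaluating at $\theta_{1,2}=(\cos t,\pm\sin t,0)$ and $\theta_{3,4}=(\cos t,0,\pm\sin t)$ gives $\cos lt=\cos^lt$. The terms of order $t^2$ give $l^2=l$, as claimed.

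To prove (a), fix the angles and apply $\partial_{x_1}-\partial_{x_2}$ to $\Delta g=0$ in the sense of distributions, with $x_4=x_1+x_2-x_3$. For a.e. $(\theta_1,\theta_2)$, the derivatives $\partial_xg(\cdot,\theta_1)$ and $\partial_xg(\cdot,\theta_2)$ are then equal to the same constant. Hence $g=\beta x+\zeta(\theta)$ with $\Delta\zeta=0$, and (a) follows.

We turn to (b). Let $\mathcal C$ be the set of quadruples of functions $\R\to[0,1]$ for which $\Pi^+=\Pi^-$ for a.e. energies with $\Delta x=0$. It is closed in $L^1_{\rm loc}(\R)^4$. Let $\pi_P$ be the law of $(f(\cdot,\theta_1),f(\cdot,\theta_2))$ under $\mu_{P,1,1}$. For a.e. $|P|<2$ we have $\pi_P\otimes\pi_P(\mathcal C)=1$, so $\mathcal C$ contains $\operatorname{supp}\pi_P\times\operatorname{supp}\pi_P$ and in particular its diagonal. Thus $(F,G,F,G)\in\mathcal C$ for $F=f(\cdot,\theta_1)$, $G=f(\cdot,\theta_2)$ and a.e. $(\theta_1,\theta_2)$. Both functions differ from $\one_{x<0}$ by an integrable function.

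Fix a generic $\theta_2$. The function $k(y)=\int G(x)\bar G(x-y)\d x$ is continuous and nonnegative, and $k(-y)-k(y)=y$. Integrating the relation $\Pi^-=\Pi^+$ in $x_2$, at fixed $x_1=x$ and $x_3=x+y$, shows that a flux of the form \eqref{eq:CHM} vanishes:
\[
k(y)\,F(x)\bar F(x+y)=k(-y)\,F(x+y)\bar F(x)\qquad\text{for a.e. }x,y,\theta_1 .
\]
If $k=0$ on $(0,\infty)$, then $\bar F(x)F(x+y)=0$ for a.e. $x$ and $y>0$, so $F=\one_{x<\zeta(\theta_1)}$.

Otherwise $k>0$ on an open interval $I\subset(0,\infty)$. The sets $\{F=0\}$ and $\{F=1\}$ are then invariant, up to null sets, under the translations by $y\in I$, hence under all translations. Neither has full measure, so both are null. The increment of $\log(F/\bar F)$ under a translation $y\in I$ is the constant $\log(k(y)/k(-y))<0$. As $I$ generates $\R$, all its increments are constant, and they are additive and continuous in $y$. Therefore $F=(1+e^{\beta(x-\zeta(\theta_1))})^{-1}$, where $\beta>0$ depends only on $k$. The previous case corresponds to $\beta=\infty$.

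In both cases $\Pi^+=\Pi^-$ forces $\Delta\zeta=0$. For $\beta=\infty$, note that if $\Delta\zeta>0$, say, then $\Pi^-=1$ and $\Pi^+=0$ on an open set of energies. So $\zeta=\int(f-M^\infty)\d x$ is affine, and the constraints on mass and momentum give $\zeta=0$. Finally $\int x(f-\one_{x<0})\d x=\pi^2/(6\beta^2)$, so the constraint on the energy gives $\beta=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:1}}
We may assume equality in \eqref{eq:lower}. By Proposition~\ref{prop:Garding}, \eqref{eq:coer} reduces to $\Dd(f)\ge cT^2\int\he\d v$. If this fails, there is a sequence as above with $\Dd(f^n)=o(T_n^3\delta_n^2)$. For each compact set $K$, we then have
\begin{equation}\label{eq:small}
\int_{K^4}(\Pi^--\Pi^+)^2\d\Gamma_n\le C_KT_n^{-3}\Dd(f^n)=o(\delta_n^2).
\end{equation}
We claim that $u^n\to0$ strongly in $L^2_{\rm loc}(X)$. This gives a contradiction, because \eqref{eq:point}, \eqref{eq:W} and \eqref{eq:tight} then imply, for every $R$,
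\[
1=\delta_n^{-2}\int\he^n\d\ell_n\le o(1)+CR^{-\gamma/2}.
\]
To prove the claim, let $\varphi=\chi_1\chi_2\chi_3\chi_4$, with $0\le\chi\in C_c(X)$ arbitrary.

Assume first that $\delta_\infty=0$, and let $g^n=u^n/(M^n\bar M^n)$. By \eqref{eq:lin} and \eqref{eq:small}, $\int\varphi(\Delta g^n)^2\d\Gamma_n\to0$. By Lemma~\ref{lem:weak}, the weak limit $g$ of $g^n$ satisfies $\Delta g=0$. Lemmas~\ref{lem:rigid}(a) and~\ref{lem:cons} give $\int ug\d\ell_\infty=0$, that is $g=0$. When $(\Delta g^n)^2$ is expanded, the cross terms therefore vanish in the limit, again by Lemma~\ref{lem:weak}. Hence $\int\varphi(g^n_1)^2\d\Gamma_n\to0$, and the claim follows from \eqref{eq:marg}.

Assume now that $\delta_\infty>0$. The quartic terms cancel in
\[
\Pi^--\Pi^+=f_1A(f)-f_3f_4+f_2f_3f_4,\qquad A(f)=f_2(1-f_3-f_4)+f_3f_4=f_2\bar f_3\bar f_4+\bar f_2f_3f_4 .
\]
So Lemma~\ref{lem:weak} and \eqref{eq:small} show that the weak limit $M^\infty+\delta_\infty u$ of $f^n$ satisfies $\Pi^+=\Pi^-$. Lemmas~\ref{lem:cons} and~\ref{lem:rigid}(b) give $u=0$.

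Let $q^n=f^n-M^n\rightharpoonup0$. Along a subsequence, $(q^n)^2$ and $q^nf^n$ have a common weak-$\star$ limit $\vartheta\ge0$. Integrate $\varphi\,q^n_1(\Pi^--\Pi^+)$ against $\Gamma_n$, and substitute $f^n=M^n+q^n$ in the term $f_2f_3f_4$. Lemma~\ref{lem:weak} applies to all the resulting terms but one, and \eqref{eq:small} yields
\[
\int\varphi\,\vartheta_1A(M^\infty)\d\Gamma_\infty+\int\prod_{i=1}^4(\chi q^n)_i\d\Gamma_n\longrightarrow0 .
\]
As in \cite{LiuLu}, the second integral is nonnegative: given $v_1+v_2$ and $|z|$, the pairs $(v_1,v_2)$ and $(v_3,v_4)$ are independent with the same law. Since $A(M^\infty)>0$, \eqref{eq:marg} gives $\vartheta=0$. This proves the claim, and thus \eqref{eq:coer}.

For $\gamma=2$, \eqref{eq:point} and \eqref{eq:W} give $h\le CW\he$, whence Cercignani's inequality.

For the optimality, let $B\le C\jb z^2$ and take $f=M+M\bar M\,\theta^1\theta^2\theta^3$, which belongs to $\Aa_T$. Then $H(f)\ge cT$. All the ratios $f_i/M_i$ and $\bar f_i/\bar M_i$ lie in $[1/2,3/2]$, so $D(f)\le C\int\jb z^2|z|^{-1}\Pi_M\d\Gamma$. In \eqref{eq:rep} we have $|z|^2\ge(r_1+r_2)^2-|P|^2$, hence $\int|z|^{-1}\d|P|\le\pi/2$. Since $\Pi_M\le Ce^{-\sum_i|x_i|/2}$, we obtain $D(f)\le CT^3$.\qed

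\section{Long-time asymptotics}\label{sec:time}

From now on we assume \eqref{eq:hard}, and $f$ is the solution issued from $f^{\rm in}\in\Aa_T\setminus\{M\}$. Differential inequalities are understood in the sense of distributions. The fast particles are controlled through moments of $\he$, for which we use \eqref{eq:cross} a second time.

\begin{prop}[Moments of the distance to equilibrium]\label{prop:moments}
For every $k$, $\sup_{t\ge1}N_k(f(t))\le C_k$. Moreover, there exists $s\ge6$, independent of $T$ and $f^{\rm in}$, such that $Y=N_s(\he)$ satisfies
\begin{equation}\label{eq:Y}
Y'\le-cY+CN_0(\he),\qquad Y\le CH(f^{\rm in})\qquad\text{for }t\ge2 .
\end{equation}
\end{prop}
\begin{proof}
We start from a Povzner inequality in the spirit of \cite{Bob}. Let $S=\jb{v_1}^2+\jb{v_2}^2$. For uniform $\sigma$, the ratio $\jb{v_3}^2/S$ is uniform on a subinterval of $[0,1]$ centered at $1/2$. By convexity, the average of $\jb{v_3}^s$ is at most $2S^{s/2}/(s+2)$. Using $|z|^2\le2S$ and exchanging the two pairs, we get for $F,G\ge0$, $s\ge6$ and $k=s+\gamma$,
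\begin{multline}\label{eq:Povzner}
\int B\jb{v_1}^sF_3G_4\d\sigma\d v_1\d v_2\le\frac Cs\big[N_k(F)N_0(G)+N_0(F)N_k(G)\big]\\+C_s\big[N_{k-2}(F)N_2(G)+N_2(F)N_{k-2}(G)\big],
\end{multline}
where $C$ does not depend on $s$. Take $F=G=f$ and use \eqref{eq:loss}, whose constant does not depend on $s$ either. For large $s$, after absorbing $N_{k-2}(f)$, this gives
\[
N_s(f)'\le-cN_{s+\gamma}(f)+C_s\le-c_sN_s(f)^{1+\gamma/s}+C_s .
\]
The first claim follows.

Next, let $\nu^+=\int B\bar f_2f_3f_4\d\sigma\d v_2$, $\nu=\nu^++\nu^-$ and $\Phi=\nu^+/\nu$, with $\Phi=0$ where $\nu=0$. Equation \eqref{eq:BFD} reads $\partial_tf=\nu(\Phi-f)$. The function $\he(\cdot,M)$ is a uniform limit of smooth convex functions on $[0,1]$, so
\[
\partial_t\he\le\nu\,\he(\Phi,M)-\nu\,\he .
\]
By \eqref{eq:cross} and the triangle inequality in $L^2(B\d\sigma\d v_2)$,
\[
\nu\,\he(\Phi,M)\le2\Big(\sqrt{\nu^+\bar M}-\sqrt{\nu^-M}\Big)^2\le2\int B\Big(\sqrt{\bar M_1\bar f_2f_3f_4}-\sqrt{M_1f_2\bar f_3\bar f_4}\Big)^2\d\sigma\d v_2 .
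\]
Subtract $\sqrt{\Pi_M}$ from both square roots and telescope. The last square is then at most
\[
C\big[\he_3f_4+M_3\he_4+M_3M_4\he_2+M_1\he_2+M_1M_2(\he_3+\he_4)\big].
\]
With $G=e^{-|v|^2/T_0}$ we have $M\le CG$ and $G_1G_2=G_3G_4$. This quantity is thus bounded by $C[G_1\he_2+\he_3(f_4+G_4)+G_3\he_4]$.

We multiply by $\jb{v_1}^s$ and integrate, using \eqref{eq:loss}, \eqref{eq:Povzner} and the first claim. For $t\ge1$,
\[
Y'\le-(c-C/s)\,N_{s+\gamma}(\he)+C_sN_{s+\gamma-2}(\he).
\]
Fix $s$ large. Absorbing the last term gives $Y'\le-cN_{s+\gamma}(\he)+CN_0(\he)$, which contains the first part of \eqref{eq:Y}. Since $N_0(\he)\le H(f^{\rm in})$, H\"older's inequality shows that the continuous function $y=Y/H(f^{\rm in})$ satisfies $y'\le-cy^{1+\gamma/s}+C$ on $[1,\infty)$. Hence $y\le C$ on $[2,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:2}]
By Proposition~\ref{prop:moments}, Theorem~\ref{theo:1} applies for $t\ge2$ with a uniform constant. In particular $T^2N_0(\he)\le CD$. For $\eta\in(0,1]$, let $Z=H+\eta T^2Y$. By \eqref{eq:EDE} and \eqref{eq:Y},
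\begin{equation}\label{eq:Z}
Z'\le-(1-C\eta)D-c\eta T^2Y,\qquad Z\le CH(f^{\rm in})\qquad\text{for }t\ge2 .
\end{equation}
For $|v|\le2$ we have $\jb x\le CW$. For $|v|\ge2$, \eqref{eq:W} gives $|x|\le T^{-2}+|v|^4\le CW+|v|^4$. Hence, by \eqref{eq:point} and \eqref{eq:coer},
\[
H\le C\int\jb x\he\d v\le CT^{-2}D+CY .
\]
For a fixed small $\eta$, we infer that $Z'\le-cT^2Z$ on $[2,\infty)$. This proves the decay of $H$ for $t\ge2$, while $H\le H(f^{\rm in})$ for $t\le2$. The $L^1$ bound follows from \eqref{eq:HT}.
\end{proof}

\section{The optimal rate for hard spheres}\label{sec:exact}

In this section $B=|z|$ and $T_0=1$. We use the notation of Section~\ref{sec:coer} with $T_\infty=0$.

\subsection{The linearized problem on the Fermi surface}\label{ssec:gap}
Let $w(x)=(M^\infty\bar M^\infty)^{1/2}=\frac12\sech\frac x2$ and $\nu_0(x)=4\pi^2(\pi^2+x^2)$. For $g$ such that $\int\nu_0w^2g^2\d\ell_\infty<\infty$, set
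\[
\Ee(g)=\frac14\int w_1w_2w_3w_4\,(\Delta g)^2\d\Gamma_\infty,\qquad\|g\|^2=\int w^2g^2\d\ell_\infty .
\]
The Fourier transform of $w$ is $\pi\sech(\pi k)$, and $\sech''=\sech-2\sech^3$. It follows that
\begin{equation}\label{eq:nu0}
8\pi^2\,w*w*w=\nu_0w .
\end{equation}

\begin{lem}[Spectral gap]\label{lem:gap}
The infimum of $\Ee(g)/\|g\|^2$ under the constraints $\int w^2g\,(1,\theta,x)\d\ell_\infty=0$ equals $\lambda_\star$. It is attained by a function of the form $\psi(x)\theta^1\theta^2\theta^3$.
\end{lem}
\begin{proof}
By symmetry, $\Ee(g)=\int w_1w_2w_3w_4\,g_1(g_1+g_2-2g_3)\d\Gamma_\infty$. Under $\Gamma_\infty$, angles and energies are independent, and $(x_3,x_4)$ has density $8\pi^2$ given $\xi_1$. By Lemma~\ref{lem:Gamma}(i), $|\theta_1-\theta_3|$ and $|\theta_1+\theta_2|$ are uniform on $[0,2]$. Given $\theta_1$, the variables $\theta_3$ and $-\theta_2$ thus have density $(4\pi|\theta_1-\cdot|)^{-1}$. This kernel multiplies spherical harmonics of degree $l$ by $1/(2l+1)$.

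The form $\Ee$ therefore splits along the functions $g=\phi(x)\mathsf Y(\theta)/w(x)$, where $\mathsf Y$ is a spherical harmonic of degree $l$ and $\phi(-x)=\varsigma\phi(x)$ with $\varsigma=\pm1$. By \eqref{eq:nu0}, on such a sector it is the form of the operator
\[
\phi\mapsto\nu_0\phi-8\pi^2\beta\,w*w*\phi,\qquad\beta=\frac{2-\varsigma(-1)^l}{2l+1},
\]
in $L^2(\R)$. In the Fourier variable $y=\pi k$, this operator becomes $4\pi^4(1-\partial_y^2-2\beta\sech^2y)$. Write $2\beta=\kappa(\kappa+1)$ with $\kappa>0$. The spectrum of $-\partial_y^2-\kappa(\kappa+1)\sech^2y$ consists of $[0,\infty)$ and of the simple eigenvalues $-(\kappa-j)^2$, for integers $0\le j<\kappa$, with eigenfunctions of parity $(-1)^j$; see \cite[\S23]{LL}. We examine the sectors in turn.
\begin{itemize}
\item If $\varsigma=1$ and $l\le1$, then $\kappa=1$. The only spectral value below $4\pi^4$ is $0$, which corresponds to $g=1$ and $g=\theta^i$.
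\item If $\varsigma=-1$ and $l=0$, then $\kappa=2$. On odd functions, the only spectral value below $4\pi^4$ is $0$, which corresponds to $g=x$.
\item If $\varsigma=-1$ and $l\ge1$, then $\kappa<1$, and there is no spectrum below $4\pi^4$ on odd functions.
\item If $\varsigma=1$ and $l\ge2$, the bottom of the spectrum is $4\pi^4(1-\kappa^2)$. The largest value of $\beta$ is $3/7$, reached for $l=3$.
\end{itemize}
For $\beta=3/7$ we find $\kappa=(\sqrt{217}-7)/14$ and $4\pi^4(1-\kappa^2)=\lambda_\star$.
\end{proof}

Small entropy does not prevent $f-M$ from being of order one on a small set, where the linearization fails. To treat this set we need the inequality
\begin{equation}\label{eq:num}
\nu_0\,(1+2w^2)\ge\tfrac75\cdot4\pi^4>2\lambda_\star .
\end{equation}
For $x^2\ge4$, the first bound holds because $1+4/\pi^2>7/5$. For $x^2\le4$, use $2w^2\ge\frac12-\frac{x^2}8$ and the concavity of $(1+x^2/\pi^2)(\frac32-\frac{x^2}8)$ as a function of $x^2$. The second bound amounts to $\sqrt{217}<14.8$. In particular $\nu_0\ge4\pi^4>\lambda_\star$.

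\subsection{A sharp local inequality}

\begin{prop}\label{prop:local}
Let $\lambda\in(0,\lambda_\star)$ and $R,\Lambda>0$. There exists $\rho>0$ such that, if $T\le\rho$, $f\in\Aa_T$, $N_6(f)\le\Lambda$ and $H(f)\le\rho T$, then
\[
D(f)\ge2\lambda T^2\int_{|x|\le R}h\d v .
\]
\end{prop}
\begin{proof}
Otherwise there is a sequence with $T_n\to0$, $\delta_n\to0$ and
\begin{equation}\label{eq:contra}
D_n:=\frac{D(f^n)}{T_n^3\delta_n^2}<2\lambda I_n,\qquad I_n=\delta_n^{-2}\int_{K_R}h^n\d\ell_n,\qquad K_R=\{|x|\le R\}.
\end{equation}
The sequence $I_n$ is bounded by \eqref{eq:point}, so \eqref{eq:seq} holds. Write the weak limit of $u^n$ as $u=w^2g$. By Lemma~\ref{lem:cons}, $g$ satisfies the constraints of Lemma~\ref{lem:gap}.

Let $K\supset K_R$ be compact and $S_n=K\cap\{|f^n-M^n|>\delta_n^{1/2}\}$, so that $\ell_n(S_n)\le\delta_n$. Set
\[
\phi^n=\log\frac{f^n\bar M^n}{\bar f^nM^n},\qquad p^n=\delta_n^{-1}\phi^n\one_{K\setminus S_n}.
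\]
Uniformly on $K\setminus S_n$,
\begin{equation}\label{eq:Taylor}
u^n=(1+o(1))\,w^2p^n,\qquad h^n=(\tfrac12+o(1))\,\delta_n^2w^2(p^n)^2,\qquad\he^n=(\tfrac14+o(1))\,\delta_n^2w^2(p^n)^2 .
\end{equation}
Hence $q^n:=p^n-g\rightharpoonup0$ in $L^2(K)$. Since $K$ is arbitrary, \eqref{eq:tight} and lower semicontinuity give $\int\nu_0w^2g^2\d\ell_\infty<\infty$. Therefore $\Ee(g)\ge\lambda_\star\|g\|^2$.

Fix a small $\eta>0$. For $\chi\in C_c(\R;[0,1])$, let $\Omega=\prod_i\chi(x_i)w(x_i)$ and define $\nu_\chi$ by $w_1^2\nu_\chi(x_1)=8\pi^2\iint\Omega\d x_3\d x_4$. By \eqref{eq:nu0}, we can choose $\chi$ such that
\[
\nu_\chi\ge(1-\eta)\nu_0\quad\text{on }K_R,\qquad\frac14\int\Omega(\Delta g)^2\d\Gamma_\infty\ge(1-\eta)\Ee(g).
\]
We then fix $K\supset\operatorname{supp}\chi\times\Sp$. By Lemma~\ref{lem:Gamma}(i), the density of the first marginal of $\Omega\Gamma_n$ converges uniformly to $w^2\nu_\chi$. By \eqref{eq:bil}, for $i\ne j$ and $F\ge0$,
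\begin{equation}\label{eq:rare}
\int_{K^4}F_i\,\one_{S_n}(\xi_j)\d\Gamma_n\le C_K\,\delta_n^{1/3}\|F\|_{L^1(K)} .
\end{equation}

The integrand of the dissipation is $\mathcal J=\mathfrak L(\Pi^-,\Pi^+)(\Delta\phi^n)^2$, where $\mathfrak L$ is the logarithmic mean. If the four points lie in $K\setminus S_n$, then $\mathcal J\ge(1-o(1))\delta_n^2\Omega(\Delta p^n)^2$. Suppose next that $\xi_1\in S_n$ and that the three other points lie in $K\setminus S_n$. Then $\Pi^-=(1+o(1))\Pi_Mf^n_1/M^n_1$ and $\Pi^+=(1+o(1))\Pi_M\bar f^n_1/\bar M^n_1$. Since $\mathfrak L$ is monotone and homogeneous, Young's inequality gives
\[
\mathcal J\ge(1-\eta-o(1))\,\frac\Omega{w_1^2}\,(f^n_1-M^n_1)\phi^n_1-C_\eta\delta_n^2\sum_{j=2}^4(p^n_j)^2 .
\]
Both sides are infinite if $f^n_1\in\{0,1\}$. We integrate these bounds over the corresponding disjoint sets, counting the four possible positions of the exceptional point and keeping it in $K_R$. By \eqref{eq:rare},
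\[
D_n\ge\frac14\int\Omega(\Delta p^n)^2\d\Gamma_n+\frac{1-3\eta}{\delta_n^2}\int_{S_n\cap K_R}\nu_0\,(f^n-M^n)\phi^n\d\ell_n-o(1).
\]

Write $p^n=g+q^n$. By Lemma~\ref{lem:weak}, the first term equals
\[
\frac14\int\Omega(\Delta g)^2\d\Gamma_\infty+\int\nu_\chi w^2(q^n)^2\d\ell_n+o(1)\ \ge\ (1-\eta)\lambda_\star\int_{K_R}w^2(p^n)^2\d\ell_n-o(1).
\]
For the second term, Pinsker's inequality and \eqref{eq:point} give
\[
(f^n-M^n)\phi^n=h^n+h(M^n|f^n)\ge h^n+2(f^n-M^n)^2\ge(1+2M^n\bar M^n)\,h^n .
\]
By \eqref{eq:num}, its integrand is at least $2\lambda_\star h^n$ for large $n$. In view of \eqref{eq:Taylor}, we have shown that $D_n\ge2(1-3\eta)\lambda_\star I_n-o(1)$. If $(1-3\eta)\lambda_\star>\lambda$, then \eqref{eq:contra} forces $I_n\to0$ and $D_n\to0$. This contradicts Theorem~\ref{theo:1}, which gives $D_n\ge c$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:3}}
Let $\lambda<\lambda'<\lambda''<\lambda_\star$ and $R\ge1$. On $\{|x|>R\}$, the weight $|x|$ is at most $CW/R$ if $|v|\le2$, at most $C\sqrt T\,W$ if $2<|v|\le T^{-1/2}$, and at most $T|v|^6$ if $|v|>T^{-1/2}$. By \eqref{eq:point} and \eqref{eq:coer}, for $t\ge2$,
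\[
H\le\int_{|x|\le R}h\d v+C\big(R^{-1}+\sqrt T\big)T^{-2}D+CTY .
\]
We apply Proposition~\ref{prop:local} with $\lambda''$ and with the bound $\Lambda$ of Proposition~\ref{prop:moments}. By Theorem~\ref{theo:2} and \eqref{eq:HT}, the condition $H\le\rho T$ holds for $t\ge t_0=2+\tau_0T^{-2}$, where $\tau_0$ depends only on $\rho$. Choosing first $R$ large and then $T$ small, we obtain
\[
D\ge2\lambda'T^2(H-CTY)\qquad\text{for }t\ge t_0 .
\]
In \eqref{eq:Z}, take $\eta$ such that $(1-C\eta)\lambda'\ge\lambda$. Then, for $t\ge t_0$ and $T$ small enough,
\[
Z'\le-2\lambda T^2H-(c\eta-CT)\,T^2Y\le-2\lambda T^2Z .
\]
Since $Z(t_0)\le CH(f^{\rm in})$ and $T^2t_0\le2+\tau_0$, this proves \eqref{eq:sharp}.

Let now $\lambda>\lambda_\star$. By Lemma~\ref{lem:gap} and density, there is $g^0=\psi(x)\theta^1\theta^2\theta^3$ with $\psi\in C_c(\R)$ and $\Ee(g^0)<\lambda\|g^0\|^2$. Define
\[
\Ee_T(g)=\frac14\int\Pi_M(\Delta g)^2\d\Gamma,\qquad\|g\|_T^2=\int M\bar Mg^2\d v .
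\]
As $T\to0$, we have $T^{-1}\|g^0\|_T^2\to\|g^0\|^2$ and $T^{-3}\Ee_T(g^0)\to\Ee(g^0)$, by \eqref{eq:rep} and the exponential decay of $\Pi_M$. Thus, for every small $T$,
\begin{equation}\label{eq:Ray}
\Ee_T(g^0)<\lambda T^2\|g^0\|_T^2 .
\end{equation}
Fix such a $T$, let the constants depend on it, and assume that \eqref{eq:sharp} holds.

The weights $M\bar M$ and $\Pi_M$ are comparable to $e^{-|v|^2/T}$ and $e^{-(|v_1|^2+|v_2|^2)/T}$. The classical linearized hard-sphere operator is the sum of a bounded operator and of a multiplication comparable to $\jb v$ \cite[Chapter 7]{CIP}. Hence $\Ee_T+\|\cdot\|_T^2$ is equivalent to the squared norm of $\mathcal V=L^2(\jb vM\bar M\d v)$. Let $\mathcal L\ge0$ be the self-adjoint operator associated with the closed form $\Ee_T$ on $\mathcal V$.

For small $\delta>0$, let $f_\delta$ be the solution issued from $M+\delta M\bar Mg^0\in\Aa_T$. Its initial entropy is $O(\delta^2)$. Along a sequence $\delta\to0$, the function $(f_\delta-M)/(\delta M\bar M)$ converges weakly in $L^2_{\rm loc}([0,\infty)\times\R^3)$ to some $g$. By \eqref{eq:EDE} and Proposition~\ref{prop:Garding}, $\int_0^tN_1(\he)\le C\delta^2(1+t)$. Lower semicontinuity, used as after \eqref{eq:Taylor}, shows that $g\in L^2_{\rm loc}([0,\infty);\mathcal V)$. In the same way, \eqref{eq:sharp} gives
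\begin{equation}\label{eq:fast}
\|g(t)\|_T^2\le Ce^{-2\lambda T^2t}\qquad\text{for a.e. }t .
\end{equation}

By \eqref{eq:lin} at fixed temperature, $\delta^{-1}(\Pi^--\Pi^+)$ converges weakly to $\Pi_M\Delta g$ on bounded sets of times and velocities. On $(0,t)\times\{|v_1|^2+|v_2|^2>L^2\}$, its $L^1$ norm with respect to time and $\Gamma$ is at most $C\sqrt{t/L}$. This follows from the Cauchy--Schwarz inequality, since $\int_0^\infty\Dd\le C\delta^2$ and since the energy bound gives $\int(\Pi^++\Pi^-)\d\Gamma\le C/L$ over this set of velocities.

We can thus pass to the limit in $\frac{\mathrm d}{\mathrm dt}\int f_\delta\varphi=-\frac14\int(\Pi^--\Pi^+)\Delta\varphi\d\Gamma$ for bounded $\varphi$. Bounded functions are dense in $\mathcal V$, so $g$ is the variational solution of $\partial_tg+\mathcal Lg=0$ with $g(0)=g^0$. Jensen's inequality for the spectral measure of $g^0$ gives
\[
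\|g(t)\|_T^2\ge\|g^0\|_T^2\,\exp\Big(-2t\,\frac{\Ee_T(g^0)}{\|g^0\|_T^2}\Big).
\]
For large $t$, this is incompatible with \eqref{eq:Ray} and \eqref{eq:fast}, which completes the proof.\qed

\end{document}
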